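# The Subleading Magnetic Field and a Central Limit Theorem for CLE Carpets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $\kappa\in(8/3,4]$, we study the area of the set of points whose $\mathrm{CLE}_\kappa$ loop has conformal radius less than $\varepsilon$. Its second order behaviour as $\varepsilon\to0$ changes at $\kappa_*=(16+8\sqrt{17})/13\approx3.768$. For $\kappa<\kappa_*$, the first correction to the carpet measure is a non-Gaussian random distribution. It is determined by the CLE, supported on the carpet, and conformally covariant with dimension $1-2/\kappa+5\kappa/32$. This is the dimension of the subleading magnetic field of the tricritical Potts model, equal to $7/8$ in the tricritical Ising case. For $\kappa>\kappa_*$, the first correction is a non-degenerate white noise on the carpet. Such a noise also gives the next term when $\kappa<\kappa_*$.

## 1 Introduction

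The conformal loop ensembles $\mathrm{CLE}_\kappa$ were introduced by Sheffield [20] to describe scaling limits of planar loop models. For $\kappa\in(8/3,4]$, Sheffield and Werner [21] characterized them by conformal invariance and a restriction property. The points surrounded by no loop form the carpet. Schramm, Sheffield and Wilson [19] found the law of the conformal radius of the loop around a given point. Together with the work of Nacu and Werner [12], this shows that the carpet has dimension $d=1+2/\kappa+3\kappa/32$. Miller and Schoug [9] and Cai and Li [2] constructed a conformally covariant measure on the carpet. Recently, Miller and Yuan [11] recovered the canonical CLE measure from the Minkowski content and from several other approximations. This measure is the volume of the boundary cluster and plays the role of the leading magnetic field; see [6, 3] for the related limits in percolation and in the Ising model. All these results concern the first order.

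Coulomb gas theory predicts a second magnetic field, of dimension $1-2/\kappa+5\kappa/32$ [4, 13]. For $\kappa\le4$ it belongs to the tricritical Potts model with $4\cos^2(4\pi/\kappa)$ states. For $\kappa=16/5$ it is the field $\sigma'$ of the tricritical Ising model. Its effect on averaged quantities has been measured numerically [23, 24], but to our knowledge it has not been constructed as a random field. Garban and Kupiainen [5] ask which primary fields are random distributions, and give strong evidence that the Ising energy field is not one. We consider here two linked problems. Can the subleading magnetic field be read off from a single sample of the carpet? How does the volume of the carpet fluctuate around its limit?

There are two obstacles. The field is signed, so constructions based on positivity are not available. Moreover, the layer of width $\varepsilon$ along one macroscopic loop has area of order $\varepsilon^{1-\kappa/8}$, which is much larger than the terms we are looking for. The contributions of the two sides of each loop must therefore be shown to cancel.

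We overcome these obstacles by writing the area as one stochastic integral along the exploration tree. As in the coupling of SLE with the free field [18], brackets are given by Hadamard's formula for the Green function. The main new step is a pathwise bound, Proposition 2.3, on the bracket produced at each scale. Integrals of conformal radius martingales have been used for first order contents in [8] and, at $\kappa=4$, through imaginary chaos in [17]. We center the area by the limits of those eigenfunction martingales which grow at more than half the top rate. This centering is due to Kesten and Stigum [7] and Athreya [1] for multitype branching processes, and is used for superprocesses by Ren, Song and Zhang [14].

### 1.1 Conformal loop ensembles

Throughout, $\kappa\in(8/3,4]$ and $D$ is a bounded simply connected domain. We write $\mathrm{CR}(z,U)$ for the conformal radius of $U$ seen from $z$. It lies between $\mathrm{dist}(z,\partial U)$ and $4\,\mathrm{dist}(z,\partial U)$.

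Let $\Gamma$ be a non-nested $\mathrm{CLE}_\kappa$ in $D$. It is a countable family of disjoint simple loops with the following properties [21].

**(a)** Its law is conformally invariant, and each fixed point is a.s. surrounded by a loop.

**(b)** Fix a square grid. Remove from $D$ the closure of the union of the grid lines, the loops meeting them, and the interiors of these loops. Given the removed loops, the other loops form independent copies of $\mathrm{CLE}_\kappa$ in the remaining components.

Let $e^{-T_z}$ be the conformal radius, seen from $z$, of the interior of the loop around $z$. Put $\tau_0(z):=-\log\mathrm{CR}(z,D)$. Let $\mathcal B_c(D)$ be the set of bounded Borel functions with compact support in $D$. The object of study is
$$X_t(f):=\int_D f(z)\mathbf 1_{\{T_z>t\}}\,dz,\qquad f\in\mathcal B_c(D).$$

### 1.2 The angle diffusion

Put $\delta:=3-8/\kappa\in(0,1]$ and $m(\theta):=|\sin(\theta/2)|^{\delta-1}\ge1$. Let $\vartheta$ be the diffusion on $(-2\pi,2\pi)$ with scale density $1/m$ and generator
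$$\mathcal Lg=\frac{\kappa}{2m}(mg')'=\frac\kappa2g''+\frac{\kappa-4}{2}\cot(\theta/2)\,g',$$
killed at the time $T$ when it reaches $\pm2\pi$. It spends zero time at $0$, and its excursions have symmetric signs. Its semigroup $P_r$ is self-adjoint on $L^2(m)$, whose inner product is denoted by $\langle\cdot,\cdot\rangle$.

Since $m$ and $1/m$ are integrable, $\mathcal L$ is a regular Sturm–Liouville operator with Dirichlet conditions. Let $\phi_0,\phi_1,\dots$ be its even eigenfunctions, with $\phi_k(0)=1$ and eigenvalues $-\lambda_0>-\lambda_1>\cdots$. The ground state is $\phi_0$. We have
$$u(r,\theta):=\mathbb P_\theta(T>r)=\sum_{k\ge0}c_ke^{-\lambda_kr}\phi_k(\theta),\qquad r>0.$$
No $c_k$ vanishes, because $\lambda_k\langle1,\phi_k\rangle=-\kappa\,(m\phi_k')(2\pi)\neq0$. The law of $T$ under $\mathbb P_0$ is given in [19, Theorem 1], and comparing the two expansions yields
$$\lambda_k=\frac\kappa8\Big[\big(k+\tfrac12\big)^2-\big(1-\tfrac4\kappa\big)^2\Big],\qquad c_k=(-1)^{k+1}\frac{\kappa(2k+1)\cos(4\pi/\kappa)}{8\pi\lambda_k}.$$
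Thus $\lambda_0=2-d$ and $\lambda_1=\lambda_0+\kappa/4=1-2/\kappa+5\kappa/32$. Define
$$\lambda_*:=1+\lambda_0/2,\qquad J:=\#\{k:\lambda_k<\lambda_*\}.$$
The condition $\lambda_k<\lambda_*$ says that $2-\lambda_k>d/2$. We always have $\lambda_0<\lambda_*<\lambda_2$, while $\lambda_1<\lambda_*$ is equivalent to $13\kappa^2-32\kappa-64<0$. Hence $J=2$ if $\kappa<\kappa_*$, and $J=1$ otherwise.

### 1.3 Main results

The proofs of the two theorems below are given in Section 3. We write $\|\cdot\|_p$ for the norm in $L^p(\mathbb P)$.

#### 1.3.1 The two magnetic fields

**Theorem 1.1** *For $0\le k<J$ and $f\in\mathcal B_c(D)$, there are $\Gamma$-measurable random variables $\sigma_k(f)=\sigma_k^D(f)\in L^2(\mathbb P)$, linear in $f$, with the following properties.*

*(1) Put*
$$Y_t(f):=X_t(f)-\sum_{k<J}c_ke^{-\lambda_kt}\sigma_k(f).$$
*For each compact $K\subset D$ there is $C$ such that, for all large $t$ and all $f$ supported in $K$,*
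$$\|Y_t(f)\|_2\le C\|f\|_\infty e^{-\lambda_*t}.\tag{1.1}$$
*If $\kappa=\kappa_*$, the right side is to be multiplied by $t$.*

*(2) $\mathbb E\,\sigma_k(f)=\int_Df(z)\,\mathrm{CR}(z,D)^{-\lambda_k}dz$.*

*(3) If $\psi:D\to D'$ is conformal and $\sigma_k^{D'}$ is built from $\psi(\Gamma)$, then a.s.*
$$\sigma_k^{D'}(f)=\sigma_k^D\big(|\psi'|^{2-\lambda_k}f\circ\psi\big).$$

*(4) $\sigma_0$ is given by a random Radon measure $\mu$. If $\kappa<\kappa_*$, then $\sigma_1$ has a version in $H^{-\alpha}_{\rm loc}(D)$ for every $\alpha>1$. Both are supported on the carpet.*

In particular, for $\kappa<\kappa_*$,
$$\sigma_1(f)=\lim_{t\to\infty}c_1^{-1}e^{\lambda_1t}\big(X_t(f)-c_0e^{-\lambda_0t}\mu(f)\big)\quad\text{in }L^2(\mathbb P).\tag{1.2}$$
We call $\sigma_1$ the *subleading magnetic field of the carpet*. It is not Gaussian: if $f\ge0$ has positive integral and sufficiently small support, then $\sigma_1(f)$ has positive mean and an atom at $0$.

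#### 1.3.2 The central limit theorem

**Theorem 1.2** *Let $\kappa\ne\kappa_*$. There is $\rho\in(0,\infty)$, depending only on $\kappa$, such that for every $f\in C_c(D)$ and every bounded $\Gamma$-measurable $\xi$,*
$$\lim_{t\to\infty}\mathbb E\Big[\xi\exp\{ie^{\lambda_*t}Y_t(f)\}\Big]=\mathbb E\Big[\xi\exp\{-\tfrac12\rho^2\mu(f^2)\}\Big].$$
*Moreover, $e^{2\lambda_*t}\,\mathbb EY_t(f)^2\to\rho^2\,\mathbb E\mu(f^2)$.*

**Corollary 1.3** *Let $\kappa\neq\kappa_*$ and $\alpha>1$. Jointly with $\Gamma$, the field $e^{\lambda_*t}Y_t$ converges in law in $H^{-\alpha}_{\rm loc}(D)$ to $\rho\mathcal W$. Given $\Gamma$, the field $\mathcal W$ is centered Gaussian with covariance $\int fg\,d\mu$.*

**Proof:** Finite-dimensional convergence follows by linearity. After multiplication by a smooth cutoff, the Fourier coefficients have bounded second moments by (1.1). This gives tightness. $\Box$

**Corollary 1.4** *Let $f\in C_c(D)$ be nonnegative and nonzero. If $\kappa\ne\kappa_*$, then*
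$$\big\|c_0^{-1}e^{\lambda_0t}X_t(f)-\mu(f)\big\|_2\asymp e^{-t\min(\kappa/4,\,d/2)}.$$
*If $\kappa=\kappa_*$, this norm lies between positive multiples of $e^{-td/2}$ and $te^{-td/2}$. If $\kappa>\kappa_*$, the modulus of the expression under the limit in (1.2) tends to infinity in probability on $\{\mu(f)>0\}$.*

**Proof:** Combine Theorems 1.1 and 1.2. The lower bound at $\kappa_*$ is contained in Lemma 3.6. $\Box$

**Remark 1.5** The field $\sigma_1$ exists for $\kappa=3$ (Ising spin clusters), $\kappa=16/5$ (tricritical Ising) and $\kappa=24/7$ (tricritical three-state Potts). Its dimensions there are $77/96$, $7/8$ and $20/21$. For $\mathrm{CLE}_4$ we have $\lambda_1=9/8>17/16=\lambda_*$, so the noise dominates.

**Remark 1.6** At the single value $\kappa_*$ we obtain the exponent of the error, but not a limit law. All results concern the continuum, and we do not prove convergence of a lattice observable to $\sigma_1$.

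## 2 Preliminaries

From now on $K\subset D$ is compact, and $A\lesssim B$ means that $A\le CB$ with a constant independent of the scale under consideration.

### 2.1 The exploration tree

We generate $\Gamma$ by the symmetric branching $\mathrm{SLE}_\kappa(\kappa-6)$ process. Its branch towards $z$ is a radial Loewner chain of domains $U^z_t$, $\tau_0(z)\le t\le T_z$, with $\mathrm{CR}(z,U_t^z)=e^{-t}$. Let $\Phi^z_t:\mathbb D\to U^z_t$ be the conformal map sending $0$ to $z$ and $1$ to the tip. Write the force point as $\Phi_t^z(e^{-i\vartheta^z_t})$, with $\vartheta^z$ continuous. We use the following known facts.

**(E1)** The process $\vartheta^z$ is the angle diffusion started from $0$ at time $\tau_0(z)$. Its path on an interval determines the increments of the driving function on that interval. During each excursion of $\vartheta^z$, the chain is an ordinary $\mathrm{SLE}_\kappa(\kappa-6)$ tracing a loop. The angle reaches $\pm2\pi$ at time $T_z$, when the loop around $z$ closes.

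**(E2)** The branches towards two points agree, up to a time change, until the points are disconnected. Afterwards they are conditionally independent. The loops traced by all the branches form a $\mathrm{CLE}_\kappa$.

**(E3)** The trace of a branch is relatively closed in $D$ and has Hausdorff dimension at most $1+2/\kappa$.

For (E1) and (E2), see [20, 21], [19, Section 2.1] and [22, Section 2]. As for (E3), a branch is a finite concatenation of chordal pieces [22]. By [10, Sections 5 and 7], each piece is a continuous curve made of a trunk, which is an $\mathrm{SLE}_{16/\kappa}$ with boundary force points, and countably many $\mathrm{SLE}_\kappa$ loops. By [16], these have dimensions at most $1+2/\kappa$ and $1+\kappa/8\le1+2/\kappa$.

We now put the whole tree on one time axis. Fix a dense sequence $(z_i)$ in $D$. Run the branch towards $z_1$, then the untraced part of the branch towards $z_2$, and so on, each at the speed of its own parameter $t$. The nonempty pieces start from angle $0$, so their durations are independent copies of $T$. The resulting time $s$ therefore ranges over $[0,\infty)$. Let $(\mathcal F_s)$ be the filtration and $\gamma_s$ the trace up to time $s$. Note that $\Gamma$ is $\mathcal F_\infty$-measurable.

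Let $G_s$ be the Green function of $D\setminus\gamma_s$, with singularity $-\log|z-w|$. Let $e^{-\tau_s(z)}$ be the conformal radius of the component of $z$. If the component being explored at time $s$ is $U_t^{z_i}$, put
$$H_s:=\Pi\circ(\Phi_t^{z_i})^{-1}\ \text{ on }U^{z_i}_t,\qquad \Pi(y):=\frac{1-|y|^2}{|1-y|^2},$$
and $H_s:=0$ elsewhere. The Loewner equation gives Hadamard's formulas
$$d\tau_s(z)=H_s(z)^2ds,\qquad dG_s(z,w)=-H_s(z)H_s(w)\,ds,\tag{2.1}$$
the second as long as $z$ and $w$ lie in one component. If $z$ has angle $\theta$ and $w=\Phi^z_t(y)$, then the angle of $w$ is
$$\Theta(y,\theta):=\int_{-\theta}^0\Pi(ye^{-ix})\,dx.\tag{2.2}$$

Let $\mathfrak s$ be the scale function of $\vartheta$. Define the Brownian motion $B^z$, started from $0$ at time $\tau_0(z)$, by $d\mathfrak s(\vartheta^z)=\sqrt\kappa\,\mathfrak s'(\vartheta^z)\,dB^z$. Concatenating the increments of the $B^{z_i}$ gives an $(\mathcal F_s)$-Brownian motion $B$. For each $z$,
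$$B^z_{\tau_s(z)}=\int_0^sH_{s'}(z)\,dB_{s'}.\tag{2.3}$$
Indeed, by (E2) and (2.1), both sides are continuous local martingales with bracket $\int H(z)^2ds$. By (2.2) and Itô's formula, their difference has no bracket while a loop is being traced. The remaining times form a Lebesgue null set.

The process $\mathfrak s(\vartheta)$ is a Brownian motion time-changed by one of its own additive functionals, so it is a pure martingale. Hence every square integrable functional of $\vartheta^z$ is its mean plus a stochastic integral against $B^z$ [15, Section V.4]. For a martingale of the form $g(t,\vartheta_t^z)$, Itô's formula off the zero set shows that the integrand is $\sqrt\kappa\,\partial_\theta g$. In particular, for $t>\tau_0(z)$,
$$\mathbf 1_{\{T_z>t\}}=u(t-\tau_0(z),0)+\sqrt\kappa\int_{\tau_0(z)}^{t\wedge T_z}\partial_\theta u(t-t',\vartheta^z_{t'})\,dB^z_{t'},\tag{2.4}$$
$$e^{\lambda_kt}\phi_k(\vartheta^z_t)\mathbf 1_{\{T_z>t\}}=e^{\lambda_k\tau_0(z)}+\sqrt\kappa\int_{\tau_0(z)}^{t\wedge T_z}e^{\lambda_kt'}\phi_k'(\vartheta^z_{t'})\,dB^z_{t'}.\tag{2.5}$$

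### 2.2 Estimates on the angle diffusion

Set $u(r,\theta):=1$ for $r\le0$, and define
$$u_j(r,\theta):=u(r,\theta)-\sum_{k<j}c_ke^{-\lambda_kr}\phi_k(\theta),\qquad\nu(g):=\frac{\langle g,\phi_0\rangle}{\langle\phi_0,\phi_0\rangle}.$$

**Lemma 2.1** *Each $\phi_k'$ is bounded. For bounded Borel $g$,*
$$e^{\lambda_0r}P_rg\to\nu(g)\phi_0\quad\text{uniformly as }r\to\infty.\tag{2.6}$$
*Moreover,*
$$|u_j(r,\theta)|+|\partial_\theta u_j(r,\theta)|\lesssim e^{-\lambda_jr},\qquad r\ge1,\tag{2.7}$$
$$|\partial_\theta u(r,\theta)|\lesssim r^{-1/2}\wedge(2\pi-|\theta|)^{-1},\qquad 0<r\le1,\tag{2.8}$$
*and $\theta\,\partial_\theta u\le0$.*

**Proof:** Let $g$ be in the domain of $\mathcal L$. Since $g(\pm2\pi)=0$, the continuous function $mg'$ vanishes somewhere. Integrating $(mg')'=2m\mathcal Lg/\kappa$ and using $m\ge1$, we get
$$\|g\|_\infty+\|g'\|_\infty\lesssim\|\mathcal Lg\|_{L^2(m)}.$$
With the spectral theorem, this proves the first assertion, (2.6) and (2.7).

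Fix $r>0$ and put $q:=-m\,\partial_\theta u(r,\cdot)$ on $[0,2\pi]$. Then $q(0)=0$, and $q$ is nondecreasing because $\partial_ru\le0$. This gives the sign of $\partial_\theta u$. It also gives
$$1\ge u(r,\theta)\ge q(\theta)\int_\theta^{2\pi}\frac{dx}{m(x)},$$
so that $|\partial_\theta u|=q/m\lesssim(2\pi-\theta)^{-1}$.

Now let $r\le1$ and $g(\theta):=1\wedge r^{-1/2}(2\pi-|\theta|)$. Since $xe^{-x}\le1-e^{-x}\le1\wedge x$, the spectral theorem yields
$$\kappa r\,q(2\pi)=-r\,\partial_r\langle1,P_r1\rangle\le\langle1,(I-P_r)1\rangle\le2\|1-g\|^2_{L^2(m)}+\kappa r\|g'\|_{L^2(m)}^2\lesssim r^{\delta/2}.$$
Therefore $|\partial_\theta u|\lesssim r^{\delta/2-1}(2\pi-\theta)^{1-\delta}$. Use this bound when $2\pi-\theta\le\sqrt r$, and the previous one otherwise. $\Box$

It follows from (2.7) that, for all real $t$,
$$\mathbb P(T_z>t)\lesssim e^{-\lambda_0(t-\tau_0(z))}.\tag{2.9}$$

### 2.3 Estimates on stochastic integrals

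By an *integrand* we mean a jointly measurable family $b=(b^z_t)$, vanishing for $z$ outside a compact set, such that $b^z$ is predictable for the branch towards $z$. We always set $b_t^z=0$ for $t\notin(\tau_0(z),T_z)$. Define
$$\|b\|_*^2:=\mathbb E\int_0^\infty\Big(\int_D|b^z_{\tau_s(z)}|H_s(z)\,dz\Big)^2ds.$$
When $\|b\|_*<\infty$, put
$$N_s(b):=\int_0^s\Big(\int_Db^z_{\tau_{s'}(z)}H_{s'}(z)\,dz\Big)dB_{s'},\qquad N(b):=N_\infty(b).$$
Then $\|\cdot\|_*$ is a seminorm and $\|N(b)\|_2\le\|b\|_*$. If $\sup_z\mathbb E\int(b^z_t)^2dt<\infty$, then (2.3) and the stochastic Fubini theorem give
$$N(b)=\int_D\Big(\int b^z_t\,dB^z_t\Big)dz.\tag{2.10}$$

**Lemma 2.2** *Let $U$ be a bounded simply connected domain, and let $A:=\{w\in U:\mathrm{CR}(w,U)\le\varepsilon\}$. There is an absolute constant $C$ such that, for $z\in A$ and $\eta>0$,*
$$\int_A\big(G_U(z,w)\wedge\eta\big)\,dw\le C\varepsilon^2\eta^{1/5}.$$

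**Proof:** Every point of $A$ is within distance $\varepsilon$ of the unbounded connected set $\mathbb C\setminus U$. So a planar Brownian motion started in $A$ leaves $U$ within time $\varepsilon^2$ with probability bounded below. By the strong Markov property, its expected time in $A$ before leaving $U$ is at most $C\varepsilon^2$, from any starting point. This settles the case $\eta\ge1$.

By Beurling's estimate, the motion started at $z$ leaves $B(z,R\varepsilon)$ before leaving $U$ with probability at most $CR^{-1/2}$. Splitting the integral at this disc bounds it by $\pi\eta R^2\varepsilon^2+CR^{-1/2}\varepsilon^2$. Take $R=\eta^{-2/5}$. $\Box$

**Proposition 2.3** *Suppose that $|b^z_t|\le\mathbf 1_K(z)\mathbf 1_{[n,n+L]}(t)$, where $n\in\mathbb R$, and put $\ell(z):=\int(b_t^z)^2dt$. Then, pathwise, for $\eta\in(0,\infty]$,*
$$\iiint|b^z_{\tau_s(z)}b^w_{\tau_s(w)}|\,H_s(z)H_s(w)\mathbf 1_{\{G_s(z,w)\le\eta\}}\,ds\,dz\,dw\le C_Le^{-2n}\int_K\big(\eta\wedge\sqrt{\ell(z)}\big)^{1/5}dz.\tag{2.11}$$
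*Consequently,*
$$\|b\|_*\le C_Le^{-\lambda_*n}\Big(\int_Ke^{\lambda_0\tau_0(z)}dz\Big)^{1/2}.\tag{2.12}$$

**Proof:** Let $S_z:=\inf\{s:\tau_s(z)\ge n\}$. By symmetry, at the cost of a factor $2$, we may restrict to pairs with $S_w\le S_z<\infty$. For such a pair only times $s\ge S_z$ contribute.

By (2.1), the integral in $s$ is at most $G_{S_z}(z,w)\wedge\eta$. By (2.1) and the Cauchy–Schwarz inequality, it is also at most $\sqrt{L\ell(z)}$. It vanishes unless $w$ lies in the component of $z$ at time $S_z$.

At that time both points have conformal radius at most $e^{-n}$, and the component does not depend on $w$. Integrating in $w$ with Lemma 2.2 gives (2.11). Finally, $\ell(z)\le L\mathbf 1_{\{T_z>n\}}$, so (2.12) follows from (2.9). $\Box$

The next lemma handles the singularity in (2.8). We interpret $x_+^{-1/2}$ as $0$ for $x\le0$.

**Lemma 2.4** *There are absolute constants $c,C>0$ with the following property. Let $U$ be a bounded simply connected domain and $\tau:=-\log\mathrm{CR}(\cdot,U)$. Let $Q$ be a square of side $ce^{-t}$ containing a point $w_0\in U$ with $|\tau(w_0)-t|\le1$. Then $Q\subset U$, $\mathrm{dist}(Q,\partial U)\ge\mathrm{diam}\,Q$, $|\tau-t|\le2$ on $Q$, and*
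$$\int_Q(t-\tau(w))_+^{-1/2}dw\le C|Q|.$$

**Proof:** By scaling, take $t=0$. By Koebe's theorems, the derivatives of $\tau$ of order at most three are bounded by absolute constants on a disc of fixed radius around $w_0$. This gives the first three claims for small $c$.

Liouville's equation $\Delta\tau=4e^{2\tau}$ shows that, for small $c$, the second derivative of $\tau$ parallel to one side of $Q$ is at least $e^{-2}$ throughout $Q$. On each segment in that direction, $\{\tau<0\}$ is an interval with endpoints $x_1\le x_2$. On this interval, concavity gives $-\tau\ge\frac12e^{-2}(x-x_1)(x_2-x)$. It remains to note that $\int_{x_1}^{x_2}((x-x_1)(x_2-x))^{-1/2}dx\le\pi$. $\Box$

## 3 Proofs of the main theorems

We begin with the two lemmas needed for Theorem 1.1. For $f\in\mathcal B_c(D)$ supported in $K$ and $t>\max_K\tau_0$, define
$$M^k_t(f):=e^{\lambda_kt}\int_Df(z)\phi_k(\vartheta^z_t)\mathbf 1_{\{T_z>t\}}\,dz.$$

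**Lemma 3.1** *If $k<J$, then $M^k_t(f)$ converges in $L^2(\mathbb P)$ to*
$$\sigma_k(f):=\int_Dfe^{\lambda_k\tau_0}dz+N(b),\qquad b^z_t:=\sqrt\kappa\,f(z)e^{\lambda_kt}\phi_k'(\vartheta_t^z).\tag{3.1}$$
*Moreover,*
$$\|\sigma_k(f)-M^k_t(f)\|_2\le C\|f\|_\infty e^{-(\lambda_*-\lambda_k)t}\Big(\int_Ke^{\lambda_0\tau_0}dz\Big)^{1/2},\tag{3.2}$$
*where $C$ depends only on $\kappa$.*

**Proof:** By (2.5) and (2.10), $M^k_t(f)$ is given by (3.1) with $b$ cut off at time $t$. On $[n,n+1]$ we have $|b|\lesssim\|f\|_\infty e^{\lambda_kn}$. Apply (2.12) on each such interval and sum the geometric series. $\Box$

For a Borel function $g$ on $\mathbb R\times[-2\pi,2\pi]$, write $fg^t$ for the integrand $(z,t')\mapsto f(z)g(t-t',\vartheta^z_{t'})$. Put
$$a:=\sqrt\kappa\,\partial_\theta u_J,\qquad [g]_K:=\limsup_{t\to\infty}e^{\lambda_*t}\|\mathbf 1_Kg^t\|_*.$$
By (2.4), (2.10) and (3.1),
$$Y_t(f)=\int_Df(z)\,u_J(t-\tau_0(z),0)\,dz+N(fa^t).\tag{3.3}$$
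The first term is $O(\|f\|_\infty e^{-\lambda_Jt})$ by (2.7).

**Lemma 3.2** *If $\kappa\ne\kappa_*$, then $[a]_K<\infty$, and there are $a_n\in C_c(\mathbb R\times[-2\pi,2\pi])$, depending only on $\kappa$, such that $[a-a_n]_K\to0$ for every $K$. If $\kappa=\kappa_*$, then $\|\mathbf 1_Ka^t\|_*\lesssim te^{-\lambda_*t}$ for large $t$.*

**Proof:** We first record two bounds. If $g$ vanishes unless $n\le r\le n+1$, then (2.12) gives, for all $t$,
$$e^{\lambda_*t}\|\mathbf 1_Kg^t\|_*\lesssim e^{\lambda_*n}\|g\|_\infty.\tag{3.4}$$
If $|g|\le1$ and $g$ vanishes unless $|r|\le L$, then
$$[g]_K\le C_{K,L}\Big(\int\nu\big(g(r,\cdot)^2\big)\,dr\Big)^{1/20}.\tag{3.5}$$
To prove (3.5), apply (2.11) with $\eta=\infty$. By Hölder's inequality,
$$\mathbb E\,\ell(z)^{1/10}\le\mathbb P(T_z>t-L)^{9/10}\big(\mathbb E\,\ell(z)\big)^{1/10}.$$
By (2.6), $e^{\lambda_0(t-\tau_0(z))}\mathbb E\,\ell(z)$ converges boundedly to $\int e^{\lambda_0r}\nu(g(r,\cdot)^2)\,dr$. Now use (2.9).

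We split $a$ into three parts.

*The part $|r|>L$.* We have $|a|\lesssim e^{-\lambda_Jr}$ for $r\ge1$, and $|a|\lesssim e^{\lambda_{J-1}|r|}$ for $r\le0$. If $\kappa\neq\kappa_*$, then $\lambda_{J-1}<\lambda_*<\lambda_J$, and (3.4) gives $[a\mathbf 1_{\{|r|>L\}}]_K\to0$ as $L\to\infty$. If $\kappa=\kappa_*$, each unit interval in $1\le r\le t-\min_K\tau_0$ contributes $O(1)$ in (3.4). This accounts for the factor $t$.

*The part $0<r\le1$, $|\theta|>2\pi-\eta$.* Call it $\tilde a$. By (2.8), $|\tilde a|\lesssim r^{-1/2}$. Fix $s$ and tile the plane by squares of side $ce^{-t}$. Apply Lemma 2.4 to each square containing a point of $K$ at which $\tilde a^t$ and $H_s$ are nonzero.

On the component being explored, $H_s$ is positive and harmonic. By (2.2), so is $2\pi$ minus the modulus of the angle. By Harnack's inequality, each of these two functions varies by at most a bounded factor on such a square. Summing over the squares, we get, for any compact neighbourhood $K'$ of $K$,
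$$[\tilde a]_K\lesssim\big[\mathbf 1_{\{|r|\le2,\ |\theta|>2\pi-C\eta\}}\big]_{K'}.$$
By (3.5), this is finite and tends to $0$ with $\eta$.

*The remaining part.* It has compact support, and it is bounded by (2.7) and (2.8). Approximate it in $L^2(dr\otimes\nu)$ by continuous functions with the same bound and with support in $|r|\le L+1$. Then apply (3.5).

The set $K$ enters all these estimates only through multiplicative constants, so the $a_n$ can be chosen independently of $K$ and $D$. $\Box$

**Proof of Theorem 1.1:** Part (1) follows from (3.3) and Lemma 3.2, and part (2) from (3.1). By (1), $c_0^{-1}e^{\lambda_0t}X_t(f)\to\sigma_0(f)$ in $L^2$, and (1.2) holds when $J=2$. Hence the $\sigma_k(f)$ are $\Gamma$-measurable.

The map $\psi$ sends our exploration to an exploration of $\psi(\Gamma)$ with the same $B$, $H$ and angles. It replaces $\tau_s(z)$ by $\tau_s(z)-\log|\psi'(z)|$. So (3) follows from (3.1) by a change of variables.

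The functional $\sigma_0$ is linear and positive with locally finite mean, so it is given by a random Radon measure $\mu$. By Lemma 3.1, $\|\sigma_1(f)\|_2\le C_K\|f\|_\infty$. For $\chi\in C_c^\infty(D)$, the Fourier coefficients of $\chi\sigma_1$ therefore have bounded second moments. This gives a version in $H^{-\alpha}_{\rm loc}(D)$.

If the support of $f$ lies inside one loop, then $X_t(f)=0$ for large $t$. Hence $\sigma_k(f)=0$ a.s. on this event. Applying this to a countable dense family of test functions completes the proof of (4). $\Box$

Theorem 1.2 requires four more lemmas. The first is a law of large numbers for the shape of the unexplored domain. Let $\mathcal S$ be the compact class of univalent functions on $\mathbb D$ with $F(0)=0$ and $F'(0)=1$. Put $F^z_t:=(\Phi^z_t-z)/(\Phi_t^z)'(0)\in\mathcal S$.

**Lemma 3.3** *For each $\Psi\in C(\mathcal S\times[-2\pi,2\pi])$ there is a constant $\overline\Psi$, independent of $D$, such that for $f\in\mathcal B_c(D)$,*
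$$A_t(f,\Psi):=e^{\lambda_0t}\int_Df(z)\Psi(F^z_t,\vartheta^z_t)\mathbf 1_{\{T_z>t\}}\,dz\ \to\ \overline\Psi\,\mu(f)\quad\text{in }L^1(\mathbb P).$$

**Proof:** Fix $n>0$. Put $\psi:=(\Phi^z_{t-n})^{-1}\circ\Phi_t^z$ and $\tilde F:=\psi/\psi'(0)\in\mathcal S$. Then $|\psi'(0)|=e^{-n}$ and
$$F^z_t=F^z_{t-n}\big(\psi'(0)\tilde F\big)/\psi'(0).$$
By Koebe's theorems, $F^z_t-\tilde F=O(e^{-n})$ on compact subsets of $\mathbb D$, with deterministic constants. By (2.9), replacing $F^z_t$ by $\tilde F$ therefore changes $A_t$ by at most $\epsilon_n$ in $L^1$, where $\epsilon_n\to0$.

By (E1), $\zeta^z:=\Psi(\tilde F,\vartheta^z_t)\mathbf 1_{\{T_z>t\}}$ is a fixed bounded functional of the path of $\vartheta^z$ on $[t-n,t]$. Let $h(\theta)$ be its mean when this path starts from $\theta$. Fix $l>0$ and put $t_1:=t-n-l$. By the Markov property and martingale representation,
$$\zeta^z=P_lh(\vartheta^z_{t_1})\mathbf 1_{\{T_z>t_1\}}+\int_{t_1}^tb^z_{t'}\,dB^z_{t'}.\tag{3.6}$$
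Here $b^z$ is a predictable functional of the path after time $t_1$, and the functional depends neither on $z$ nor on $t$.

Split $b$ according to whether $|b|\le R$. By (2.10) and (2.12), the bounded part contributes $O(Re^{(\lambda_0-\lambda_*)t})$ to $A_t$ in $L^2$, which tends to $0$. For the other part, put
$$h_R(\theta):=\Big(\mathbb E_\theta\int b^2\mathbf 1_{\{|b|>R\}}\,dt'\Big)^{1/2}.$$
Its contribution in $L^1$ is at most $e^{\lambda_0t}\int|f(z)|\,P_{t_1-\tau_0(z)}h_R(0)\,dz$. By (2.6), this converges to a constant times $\nu(h_R)$. The $h_R$ are uniformly bounded and decrease to $0$ as $R\to\infty$. Hence the contribution of the stochastic integral in (3.6) tends to $0$ in $L^1$.

By (2.6) and (2.9), the first term of (3.6) contributes $e^{\lambda_0n}\nu(h)M^0_{t_1}(f)$, up to an $L^1$ error that tends to $0$ as $l\to\infty$, uniformly in $t$. Put $p_n:=e^{\lambda_0n}\nu(h)$. Lemma 3.1 now gives
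$$\limsup_{t\to\infty}\|A_t(f,\Psi)-p_n\mu(f)\|_1\le\epsilon_n.$$
Choosing $f$ with $\mathbb E\mu(f)>0$ shows that $(p_n)$ is a Cauchy sequence. Its limit is $\overline\Psi$. $\Box$

**Lemma 3.4** *For each $s<\infty$, we have $\mu(\gamma_s)=0$ a.s.*

**Proof:** Let $V$ be a disc of small radius $\varepsilon=e^{-t}$ centered in $K$. The variable $M^0_t(\mathbf 1_V)$ is nonnegative, is at most $C\varepsilon^{2-\lambda_0}$, and has mean $O(\varepsilon^2)$. Together with (3.2), applied with $\overline V$ in place of $K$, this gives $\mathbb E\mu(V)^2\lesssim\varepsilon^{4-\lambda_0}$. Covering $K$ by such discs, we get
$$\mathbb E\,(\mu\otimes\mu)\{(z,w)\in K^2:|z-w|\le\varepsilon\}\lesssim\varepsilon^{d}.$$
Thus a.s. the restriction of $\mu$ to $K$ has finite $\beta$-energy for all $\beta<d$. It therefore vanishes on every Borel set of Hausdorff dimension less than $d$. Since $1+2/\kappa<d$, the claim follows from (E3). $\Box$

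**Lemma 3.5** *For each $g\in C_c(\mathbb R\times[-2\pi,2\pi])$ there is $\rho(g)\ge0$, independent of $D$, with the following property. Let $f\in C_c(D)$, $Z_t:=e^{\lambda_*t}N(fg^t)$ and $V:=\rho(g)^2\mu(f^2)$. Then $\mathbb EZ_t^2\to\mathbb EV$, and*
$$\mathbb E[\xi e^{iZ_t}]\to\mathbb E[\xi e^{-V/2}]$$
*for every bounded $\mathcal F_\infty$-measurable $\xi$.*

**Proof:** Suppose that $g$ vanishes for $|r|>L$, and let $K$ be the support of $f$. Let $V_t(s)$ be the bracket of the continuous martingale $Z_t(s):=e^{\lambda_*t}N_s(fg^t)$.

*Step 1: the total bracket.* We have
$$V_t(\infty)=e^{2\lambda_*t}\iiint(fg^t)^z_{\tau_s(z)}\,(fg^t)^w_{\tau_s(w)}\,H_s(z)H_s(w)\,ds\,dz\,dw.$$
By (2.11) and (2.9), the region $G_s(z,w)\le\eta$ contributes $O(\eta^{1/5})$ in $L^1$, uniformly in $t$.

In the remaining region, fix $z$ and substitute $t'=\tau_s(z)=t-r$ and $w=\Phi^z_{t'}(y)$. The region becomes $|y|<e^{-\eta}$. With $F=F^z_{t'}$, we have
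$$H_s(z)H_s(w)\,ds=\Pi(y)\,dt',\qquad dw=e^{-2t'}|F'(y)|^2dy,\qquad e^{-\tau_s(w)}=e^{-t'}|F'(y)|(1-|y|^2).$$
Since $|w-z|\le C_\eta e^{-t'}$, we may replace $f(w)$ by $f(z)$ with an error $o(1)$ in $L^1$. By (2.2), the contribution of the region then equals
$$\int_{-L}^Le^{2\lambda_*r}A_{t-r}(f^2,\Psi_r)\,dr,$$
where
$$\Psi_r(F,\theta):=g(r,\theta)\int_{|y|<e^{-\eta}}g\Big(r+\log\big(|F'(y)|(1-|y|^2)\big),\,\Theta(y,\theta)\Big)\Pi(y)|F'(y)|^2dy.$$
The functions $\Psi_r$ are continuous and uniformly bounded. By Lemma 3.3 and dominated convergence, this contribution converges in $L^1$ to a constant times $\mu(f^2)$. As $\eta\to0$ these constants converge, by the $O(\eta^{1/5})$ bound. Their limit is nonnegative, and we call it $\rho(g)^2$. Thus $V_t(\infty)\to V$ in $L^1$, and in particular $\mathbb EZ_t^2\to\mathbb EV$.

*Step 2: the bracket at a fixed time.* Apply the pathwise bound (2.11) to the integrand cut off at $t'=\tau_s(z)$. For large $t$, it gives
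$$V_t(s)\lesssim e^{\lambda_0t}\,\big|\{z\in K:\ T_z>t-L,\ \mathrm{dist}(z,\gamma_s)\le e^{L-t}\}\big|.$$
The measures $e^{\lambda_0t}X_t$ converge vaguely in probability to $c_0\mu$. The set $K\cap\gamma_s$ is compact, and it is $\mu$-null by Lemma 3.4. Passing to a.s. convergent subsequences, we conclude that $V_t(s)\to0$ in probability. Hence also $Z_t(s)\to0$ in probability.

*Step 3: the characteristic function.* Stop $Z_t(\cdot)$ when its bracket reaches $R$. Then $\mathcal E_t(s):=\exp\{iZ_t(s)+V_t(s)/2\}$ is a martingale bounded by $e^{R/2}$. If $\xi$ is bounded and $\mathcal F_s$-measurable, Step 2 gives
$$\mathbb E[\xi\,\mathcal E_t(\infty)]=\mathbb E[\xi\,\mathcal E_t(s)]\to\mathbb E\xi.$$
By approximation in $L^1$, the left side has this limit for every bounded $\mathcal F_\infty$-measurable $\xi$. Replace $\xi$ by $\xi e^{-(V\wedge R)/2}$, use Step 1, and let $R\to\infty$. $\Box$

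The last lemma shows that the noise does not vanish.

**Lemma 3.6** *Let $f\in C_c(D)$ be nonnegative and nonzero. For large $t$,*
$$\|Y_t(f)\|_2+\mathbf 1_{\{J=2\}}\|Y_{t-1}(f)\|_2\gtrsim e^{-\lambda_*t}.$$

**Proof:** Let $\mathcal G$ be the $\sigma$-field generated by the loops meeting the grid of mesh $\varepsilon:=e^{-t}/8$. Every other loop lies in one square, so $T_z>t$ inside it. Hence $X_t(f)$ and $X_{t-1}(f)$ are $\mathcal G$-measurable.

If $J=1$, consider $Y_t(f)$. If $J=2$, consider $Y_t(f)-e^{-\lambda_1}Y_{t-1}(f)$, in which $\sigma_1$ cancels. In both cases the variable is $\mathcal G$-measurable up to a fixed nonzero multiple of $e^{-\lambda_0t}\mu(f)$. It is therefore enough to prove
$$\mathbb E\,\mathrm{Var}(\mu(f)\mid\mathcal G)\gtrsim\varepsilon^{2-\lambda_0}.\tag{3.7}$$

Consider the squares $Q$ contained in a fixed disc on which $f$ is bounded below by a positive constant. There are $\asymp\varepsilon^{-2}$ of them. Let $z$ be the center of $Q$, and let $U_Q$ be the component from property (b) that contains $z$, if there is one. Call $Q$ *good* if $\mathrm{CR}(z,U_Q)\ge c\varepsilon$. We claim that, for a small constant $c$,
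$$\mathbb P(Q\text{ is good})\gtrsim\varepsilon^{\lambda_0}.\tag{3.8}$$

Choose $r_0<1$ and $L$ such that, with positive probability, the loop around $0$ in $\mathbb D$ lies in $r_0\mathbb D$ and has conformal radius at least $e^{-L}$. Fix a large $n$, and let $S$ be the first zero of $\vartheta^z$ after time $t+n$. Applying (2.6) to the positive function $\mathbb P_\theta(\vartheta\text{ hits }0\text{ before }T\wedge1)$, we get
$$\mathbb P\big(S<T_z\wedge(t+n+1)\big)\gtrsim\varepsilon^{\lambda_0}.$$
On this event, $\Phi^z_S(r_0\mathbb D)$ lies inside $Q$ by Koebe's growth theorem, provided $n$ is large enough. By the strong Markov property, with conditional probability bounded below, the loop around $z$ then lies inside $Q$ and has conformal radius at least $e^{-t-n-1-L}$. Its interior is contained in $U_Q$, and (3.8) follows.

Next, in any domain, the events $\{T_z>t'\}$ and $\{T_w>t'\}$ are positively correlated. Indeed, by (2.3) and (2.4), their covariance is the mean of an integral of two values of $\partial_\theta u$ against $\kappa H_s(z)H_s(w)\,ds$. These two values have the same sign, by (2.2) and Lemma 2.1. Now suppose that $0\le f_Q\le f$, with $f_Q$ being $\mathcal G$-measurable and compactly supported in $U_Q$. Then property (b) gives
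$$\mathrm{Var}(X_{t'}(f)\mid\mathcal G)\ge\sum_{Q\text{ good}}\mathrm{Var}(X_{t'}(f_Q)\mid\mathcal G).\tag{3.9}$$

Take a nonzero $f_0\ge0$ in $C_c(\mathbb D)$ with small support. Then $\sigma_0^{\mathbb D}(f_0)$ has positive mean and an atom at $0$, so its variance is positive. Let $\Phi_Q:\mathbb D\to U_Q$ be conformal with $\Phi_Q(0)=z$ and $\Phi_Q'(0)>0$, and define $f_Q$ by
$$f_Q\circ\Phi_Q=c'f_0\,\big(\varepsilon/|\Phi_Q'|\big)^{2-\lambda_0}.$$
For a small constant $c'$, Koebe's distortion theorem gives $f_Q\le f$ on good squares. By Theorem 1.1(3), the conditional variance of $\sigma_0^{U_Q}(f_Q)$ is a fixed positive multiple of $\varepsilon^{4-2\lambda_0}$.

Multiply (3.9) by $c_0^{-2}e^{2\lambda_0t'}$, take expectations, and let $t'\to\infty$. By Fatou's lemma and (3.8),
$$\mathbb E\,\mathrm{Var}(\mu(f)\mid\mathcal G)\gtrsim\varepsilon^{-2}\,\varepsilon^{\lambda_0}\,\varepsilon^{4-2\lambda_0},$$
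which is (3.7). $\Box$

**Proof of Theorem 1.2:** Let $a_n$ be as in Lemma 3.2. Since $\lambda_J>\lambda_*$, it follows from (3.3) that
$$\lim_{n\to\infty}\limsup_{t\to\infty}e^{\lambda_*t}\big\|Y_t(f)-N(fa_n^t)\big\|_2=0.\tag{3.10}$$
By Lemma 3.5,
$$e^{\lambda_*t}\|N(fa_n^t)\|_2\to\rho(a_n)\big(\mathbb E\mu(f^2)\big)^{1/2}.$$
Taking $f\ne0$, we see that $\rho(a_n)$ converges to a finite limit $\rho$, which depends only on $\kappa$. By (3.10), both conclusions of Lemma 3.5 pass to $e^{\lambda_*t}Y_t(f)$, with $\rho$ in place of $\rho(g)$. Finally, the convergence of the second moment and Lemma 3.6 show that $\rho>0$. $\Box$

## References

[1] Athreya, K. B.: Limit theorems for multitype continuous time Markov branching processes I, II. *Z. Wahrsch. Verw. Gebiete* **12** (1969), 320–332; **13** (1969), 204–214.

[2] Cai, G. and Li, X.: On natural measures of SLE- and CLE-related random fractals. arXiv:2205.01584.

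[3] Camia, F., Garban, C. and Newman, C. M.: Planar Ising magnetization field I. Uniqueness of the critical scaling limit. *Ann. Probab.* **43** (2015), 528–571.

[4] den Nijs, M.: Extended scaling relations for the magnetic critical exponents of the Potts model. *Phys. Rev. B* **27** (1983), 1674–1679.

[5] Garban, C. and Kupiainen, A.: Energy field of critical Ising model and examples of singular fields in QFT. arXiv:2502.02554.

[6] Garban, C., Pete, G. and Schramm, O.: Pivotal, cluster, and interface measures for critical planar percolation. *J. Amer. Math. Soc.* **26** (2013), 939–1024.

[7] Kesten, H. and Stigum, B. P.: Additional limit theorems for indecomposable multidimensional Galton–Watson processes. *Ann. Math. Statist.* **37** (1966), 1463–1481.

[8] Lawler, G. F. and Sheffield, S.: A natural parametrization for the Schramm–Loewner evolution. *Ann. Probab.* **39** (2011), 1896–1937.

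[9] Miller, J. and Schoug, L.: Existence and uniqueness of the conformally covariant volume measure on conformal loop ensembles. arXiv:2201.01748.

[10] Miller, J., Sheffield, S. and Werner, W.: CLE percolations. *Forum Math. Pi* **5** (2017), e4.

[11] Miller, J. and Yuan, Y.: Minkowski content construction of the CLE gasket measure. arXiv:2604.13845.

[12] Nacu, Ş. and Werner, W.: Random soups, carpets and fractal dimensions. *J. London Math. Soc.* **83** (2011), 789–809.

[13] Nienhuis, B.: Critical behavior of two-dimensional spin models and charge asymmetry in the Coulomb gas. *J. Stat. Phys.* **34** (1984), 731–761.

[14] Ren, Y.-X., Song, R. and Zhang, R.: Central limit theorems for supercritical superprocesses. *Stoch. Proc. Appl.* **125** (2015), 428–457.

[15] Revuz, D. and Yor, M.: *Continuous Martingales and Brownian Motion*, 3rd ed. Springer, 1999.

[16] Rohde, S. and Schramm, O.: Basic properties of SLE. *Ann. of Math.* **161** (2005), 883–924.

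[17] Schoug, L., Sepúlveda, A. and Viklund, F.: Dimensions of two-valued sets via imaginary chaos. *Int. Math. Res. Not.* (2022), 3219–3261.

[18] Schramm, O. and Sheffield, S.: A contour line of the continuum Gaussian free field. *Probab. Theory Rel. Fields* **157** (2013), 47–80.

[19] Schramm, O., Sheffield, S. and Wilson, D. B.: Conformal radii for conformal loop ensembles. *Comm. Math. Phys.* **288** (2009), 43–53.

[20] Sheffield, S.: Exploration trees and conformal loop ensembles. *Duke Math. J.* **147** (2009), 79–129.

[21] Sheffield, S. and Werner, W.: Conformal loop ensembles: the Markovian characterization and the loop-soup construction. *Ann. of Math.* **176** (2012), 1827–1917.

[22] Werner, W. and Wu, H.: On conformally invariant CLE explorations. *Comm. Math. Phys.* **320** (2013), 637–661.

[23] Xu, Y., Chen, T., Zhou, Z., Salas, J. and Deng, Y.: Correction-to-scaling exponent for percolation and the Fortuin–Kasteleyn Potts model in two dimensions. arXiv:2411.12646.

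[24] Xu, Y., Salas, J. and Deng, Y.: Finite-size corrections from the subleading magnetic scaling field for the Ising and Potts models in two dimensions. arXiv:2503.07117.
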